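\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=30mm, right=30mm]{geometry}
\newtheorem{Def}{\bf Definition}[section]
\newtheorem{Thm}[Def]{\bf Theorem}
\newtheorem{Lem}[Def]{\bf Lemma}
\newtheorem{Pro}[Def]{\bf Proposition}
\newtheorem{step}{\bf Step}
\newtheorem*{claim}{\bf Claim}
\newtheorem{ThmA}{\bf Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{CorA}[ThmA]{\bf Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\title{\bf \Large Cartan subalgebras in tensor products of\\ factors without Cartan subalgebras}
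\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that absence of Cartan subalgebras is not preserved by tensor products. We construct a full $\rm II_1$ factor $N$ whose $k$-th tensor power has a Cartan subalgebra exactly when $k$ is even. Its tensor product with the hyperfinite $\rm II_1$ factor also has one. There are type III examples with any prescribed flow of weights. The proof applies, on the continuous core, the dichotomy for normalizers in tensor products with arbitrary coefficients. It then reduces the existence of a Cartan subalgebra to the monomiality of projective representations of finite groups.
\end{abstract}

\section{\bf Introduction}

A von Neumann subalgebra $A\subset M$ is a \textit{Cartan subalgebra} if it is maximal abelian, it is the range of a faithful normal conditional expectation, and its normalizer $\mathcal N_M(A)$ generates $M$. By \cite{FM75}, an algebra with separable predual has one precisely when it comes from a countable measured equivalence relation with a $2$-cocycle. If $M_1$ and $M_2$ have Cartan subalgebras, then clearly so does $M_1\ovt M_2$. This article is about the converse.

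The first factors with no Cartan subalgebras were the free group factors \cite{Vo95}. Ozawa and Popa \cite{OP07} proved that $L\F_n\ovt B$ has none either, whenever $B$ is a finite factor with the weak$^*$ completely metric approximation property. Popa and Vaes \cite{PV11,PV12} removed the approximation assumption on $B$, by making the weak compactness argument of \cite{OP07} relative to $B$.

In type III, the passage to the continuous core was used for this problem by Houdayer and Ricard \cite{HR10} and by Houdayer and Vaes \cite{HV12}. Isono \cite{Is16} combined it with relative weak compactness. He showed that $N\ovt B$ has no Cartan subalgebras if $N$ is a non-amenable subfactor with expectation of a free quantum group factor and $B$ is any $\sigma$-finite factor. See \cite{DP23,Is26} for recent rigidity results in this line.

Each of these theorems on tensor products relies on a property of $N$ which is much stronger than the absence of Cartan subalgebras. They leave open whether the absence alone is enough:
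\begin{center}
\textit{If $N$ has no Cartan subalgebras, is the same true for $N\ovt B$?}
\end{center}
Two cases are of particular interest: $B$ is the hyperfinite $\rm II_1$ factor $R$, or $B$ itself has no Cartan subalgebras. We know of no earlier answer in either case. Our aim is to answer both in the negative.

We do this by deciding the existence of Cartan subalgebras in a class of algebras built from finite groups. A projective unitary representation $\pi\colon G\to\mathcal U(\M_d)$ of a finite group is \textit{of central type} if it is irreducible and $|G|=d^2$. It is \textit{monomial} if $\Ad\pi(G)$ leaves a maximal abelian subalgebra of $\M_d$ globally invariant. The following is the main theorem. Subsection \ref{construction} describes the algebra $M$ in more detail.

\begin{ThmA}\label{thmA}
Let $\pi_n\colon G_n\to\mathcal U(\M_{d_n})$, $n\geq1$, be of central type, with $d_n\geq 2$ pairwise coprime. Let $L:=\prod_nG_n$ act on the hyperfinite $\rm II_1$ factor $Q:=\overline\bigotimes_n\M_{d_n}$ by $\alpha_l:=\bigotimes_n\Ad\pi_n(l_n)$.

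Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$ be a product of finitely generated free groups, and $\Lambda=\Lambda_1\times\cdots\times\Lambda_k$, where $\Lambda_j<\Gamma_j$ has rank two. Let $(X,\mu)$ and $(Y,\nu)$ be standard probability spaces with the following actions.
\begin{itemize}
\item $\Gamma$ and $L$ act on $X$ by commuting measure preserving Borel actions. The action of $L$ is free, $\Gamma\curvearrowright X/L$ is essentially free, and $\Lambda\curvearrowright X$ has spectral gap.
\item $\Gamma$ acts nonsingularly on $Y$, and $\Lambda$ acts trivially on $Y$.
\end{itemize}
Put $M:=(L^\infty(Y\times X)\ovt Q)^L\rtimes\Gamma$. Then the following conditions are equivalent.
\begin{itemize}
\item[$\rm(i)$] $M$ has a Cartan subalgebra.
\item[$\rm(ii)$] The continuous core of $M$ has a Cartan subalgebra.
\item[$\rm(iii)$] $\pi_n$ is monomial for all but finitely many $n$.
\end{itemize}
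\end{ThmA}

A representation of central type need not be monomial. However, its outer tensor product with its complex conjugate always is, because $\{\pi(g)\}_{g\in G}$ is an orthonormal basis of $\M_d$. This leads to the following corollary.

\begin{CorA}\label{corB}
There is a full $\rm II_1$ factor $N$ with separable predual such that
\begin{itemize}
\item[$(1)$] $N^{\ovt k}$ has a Cartan subalgebra if and only if $k$ is even;
\item[$(2)$] $N\ovt R$ has a Cartan subalgebra.
\end{itemize}
In particular $N$ has no Cartan subalgebras, while $N\ovt N$ has one. Moreover, the flow of weights of any type $\rm III$ factor with separable predual is also that of a type $\rm III$ factor satisfying $(1)$ and $(2)$.
\end{CorA}

The main implication in Theorem \ref{thmA} is $\rm(ii)\Rightarrow(iii)$. Its proof starts with a step resembling the approach of \cite{Is16}: work on the continuous core, and apply the normalizer dichotomy to a tensor product whose second factor is arbitrary. Here that factor is a corner of the core itself, which enters through the dual coaction (compare \cite{HV12}). As $\Gamma$ is an ordinary group, the form of the dichotomy in \cite{PV12} suffices. It turns a Cartan subalgebra into a $\Gamma$-invariant field of conjugacy classes of Cartan subalgebras of $Q$.

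The remaining two steps take place inside $Q$. Spectral gap forces the field to be constant, so that $L$ fixes a conjugacy class. We then show that a fixed class makes almost all $\pi_n$ monomial.

Several ingredients have predecessors. Compact groups and cocycles were used to produce factors with several Cartan subalgebras in \cite{CJ81,OP08,SV11}. Fields of Cartan subalgebras in tensor products were studied by Spaas \cite{Sp17}. Our use of spectral gap is in the spirit of Ioana's work \cite{Io13}. The extraction of a subgroup from an approximate stabilizer resembles arguments in \cite{BC20}. Non-monomial representations of central type were found by Klappenecker and R\"otteler \cite{KR03}, and the groups in Subsection \ref{examples} are variants of theirs.

\bigskip

The paper is organized as follows. Section \ref{Preliminaries} collects the facts we need and describes the algebra $M$. Section \ref{classes} studies conjugacy classes of Cartan subalgebras of $Q$, and is the technical heart of the paper. Section \ref{proofs} contains the proofs of Theorem \ref{thmA} and Corollary \ref{corB}.

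\section{\bf Preliminaries}\label{Preliminaries}

All von Neumann algebras have separable predual. We write $\tau$ for a normalized trace, and $\mathcal Z(M)$ for the center of $M$.

\subsection{\bf Cartan subalgebras and continuous cores}\label{cores}

We denote by $C(M)$ the continuous core of $M$; see \cite{Ta01}. If $M$ has a Cartan subalgebra, then so does $C(M)$ \cite[Proposition 2.6]{HR10}.

Let $A\subset M$ be a Cartan subalgebra. For a projection $e\in A$, the algebra $Ae$ is Cartan in $eMe$. If $M$ is finite and $A\subset B\subset M$, then $A$ is Cartan in $B$ \cite{Dy63}. Any faithful normal semifinite trace on $M$ is semifinite on $A$. Indeed, take a faithful normal state which factors through the expectation onto $A$. Its density commutes with $A$, and hence is affiliated with $A$.

\begin{Lem}\label{kadison}
Let $D\subset P$ be maximal abelian, and let $\Tr$ be a faithful normal trace on $P$ which is semifinite on $D$. Then every projection in $P$ of finite trace is equivalent to a projection in $D$.
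\end{Lem}

For finite $P$, see \cite{Ka84}. The general case follows by comparing the projection, on central summands, with finite projections in $D$ increasing to $1$.

\subsection{\bf Popa's intertwining techniques}

Let $A,B$ be von Neumann subalgebras of a tracial algebra $(P,\tau)$. We write $A\preceq_PB$ if there are projections $e\in A$ and $f\in B$, a normal unital $*$-homomorphism $\theta\colon eAe\to fBf$, and a nonzero partial isometry $v\in ePf$ with $av=v\theta(a)$ for $a\in eAe$. The same definition is used for subalgebras of corners of $P$.

\begin{Thm}[\cite{Po01,Po03}]\label{popa}
Each of the following conditions is equivalent to $A\preceq_PB$.
\begin{itemize}
\item[$(1)$] No net $(a_i)_i$ in $\mathcal U(A)$ satisfies $\|E_B(xa_iy)\|_2\to0$ for all $x,y\in P$.
\item[$(2)$] $L^2(P)$ contains a nonzero $A$-$B$-subbimodule finitely generated over $B$.
\item[$(3)$] $L^2(\langle P,e_B\rangle)$ contains a nonzero $A$-central vector.
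\end{itemize}
If $P$ is a $\rm II_1$ factor and $A,B$ are Cartan subalgebras, then $A\preceq_PB$ implies that $A$ and $B$ are unitarily conjugate.
\end{Thm}

We will also use that $A\preceq_PB$ implies $B'\cap P\preceq_PA'\cap P$ \cite[Lemma 3.5]{Va07}.

\subsection{\bf Normalizers in tensor products}

Let $(B,\tau)$ be an arbitrary tracial von Neumann algebra and $\F$ a non-abelian free group of finite rank. Put $P:=B\ovt L\F\subset B\ovt\B(\ell^2\F)$. The next theorem is the output of relative weak compactness and bi-exactness. It is a special case of \cite[Theorem 1.4]{PV12}, and \cite[Theorem A]{Is16} is its analogue for cores of tensor products with free quantum group factors.

\begin{Thm}\label{dichotomy}
Let $z\in P$ be a nonzero projection and $A\subset zPz$ an amenable von Neumann subalgebra. If $A\not\preceq_PB$, then $\mathcal N_{zPz}(A)''$ is amenable relative to $B$. In particular, there is then an $\mathcal N_{zPz}(A)''$-central state on $z(B\ovt\B(\ell^2\F))z$.
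\end{Thm}

\begin{Pro}[{\cite[Section 2]{Va10}}]\label{uniform}
Let $A\subset P$ be a von Neumann subalgebra such that $Az\preceq_PB$ for every nonzero projection $z\in\mathcal N_P(A)'\cap P$. Then for any $\varepsilon>0$ there is a finite set $K\subset\F$ such that every $a\in\mathcal U(A)$ lies within distance $\varepsilon$ of $L^2(B)\otimes\ell^2(K)$.
\end{Pro}

\subsection{\bf Representations of central type}\label{central}

Let $\pi\colon G\to\mathcal U(\M_d)$ be of central type. We write $\pi_g:=\pi(g)$ and normalize $\pi_e=1$. Irreducibility gives $\sum_g|\Tr\pi_g|^2=|G|=d^2$, so that $\Tr\pi_g=0$ for $g\neq e$. Hence $\{\pi_g\}_{g\in G}$ is an orthonormal basis of $L^2(\M_d,\tau)$.

Suppose that, in some unital representation of $\M_d$, a subgroup $H<G$ has a joint eigenvector: $\pi_h\xi=\chi(h)\xi$ for $h\in H$, with $\xi\neq 0$. Then $h\mapsto\overline{\chi(h)}\pi_h$ is an ordinary representation. Therefore
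$$p(H,\chi):=\frac1{|H|}\sum_{h\in H}\overline{\chi(h)}\,\pi_h\in\M_d$$
is a projection of rank $d/|H|$ which fixes $\xi$. We call it an \textit{eigenprojection} of $\pi$. There are only finitely many eigenprojections.

\begin{Lem}\label{monomial}
$\pi$ is monomial if and only if it has an eigenprojection of rank one, that is, some subgroup of order $d$ has a joint eigenvector.
\end{Lem}
\begin{proof}
If $\Ad\pi(G)$ preserves a maximal abelian subalgebra, it permutes the $d$ minimal projections transitively, and a stabilizer has order $d$. Conversely, let $p=p(H,\chi)$ have rank one. The $d$ projections $\pi_gp\pi_g^*$, $gH\in G/H$, have sum $1$ by irreducibility. So they are mutually orthogonal, and they span an invariant maximal abelian subalgebra.
\end{proof}

\subsection{\bf The algebra $M$}\label{construction}

Keep the setting of Theorem \ref{thmA}, with $L$ acting on $X$ from the right. Put
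$$B:=(L^\infty(Y\times X)\ovt Q)^L=\{b\colon Y\times X\to Q\mid b(y,xl)=\alpha_l^{-1}(b(y,x))\}.$$
The group $\Gamma$ acts on $B$ by $(\sigma_gb)(w)=b(g^{-1}w)$, and $M=B\rtimes\Gamma$. We denote the canonical unitaries by $u_g$.

Since $L$ is compact and acts freely, there is a Borel transversal $X_0\subset X$. Then $X\cong X_0\times L$, and $\mu$ is the product of a measure on $X_0$ with the Haar measure. Restriction to $Y\times X_0$ identifies $B$ with $L^\infty(Y\times X_0)\ovt Q$. Thus $\mathcal Z(B)=L^\infty(Y\times X/L)$, and essential freeness gives
\begin{equation}\label{free}
\mathcal Z(B)'\cap M=B.
\end{equation}

The Radon--Nikodym cocycle of $\Gamma\curvearrowright Y\times X$ depends only on the $Y$ variable. So $C(M)$ is the algebra obtained by the same construction from the Maharam extension $Y\times\R$. The group $\Lambda$ acts trivially on $Y\times\R$, and $\Gamma$ preserves a $\sigma$-finite measure on it. By \eqref{free} and the ergodicity of $\Lambda\curvearrowright X$,
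\begin{equation}\label{center}
\mathcal Z(M)=L^\infty(Y)^\Gamma,\qquad\mathcal Z(C(M))=L^\infty(Y\times\R)^\Gamma.
\end{equation}

\section{\bf Conjugacy classes of Cartan subalgebras}\label{classes}

We keep $\pi_n$, $L$, $Q$ and $\alpha$ as in Theorem \ref{thmA}. For Cartan subalgebras of $Q$, we write $D\sim D'$ for unitary conjugacy. The main results of this section are Proposition \ref{constant} and Theorem \ref{fixed}.

Let $\mathfrak A:=\bigotimes_n\M_{d_n}$ be the UHF algebra, which is weakly dense in $Q$. We denote by $\mathfrak A_{\leq n}$, $\mathfrak A_{(n,m]}$ and $\mathfrak A_{>n}$ the tensor products over the indicated ranges of indices.

\subsection{\bf Invariant fields of conjugacy classes}

A Cartan subalgebra $D\subset Q$ gives the $Q$-bimodule $\mathcal H_D:=L^2(\langle Q,e_D\rangle)$ with the cyclic unit vector $e_D$. The corresponding state on $\mathfrak A\otimes\mathfrak A^\op$ is
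$$\omega_D(a\otimes b^\op)=\tau(E_D(a)E_D(b)).$$
Let $\delta_n(D,D')$ be the norm of the restriction of $\omega_D-\omega_{D'}$ to $\mathfrak A_{>n}\otimes\mathfrak A_{>n}^\op$. It decreases with $n$.

\begin{Lem}\label{tail}
If $D\sim D'$, then $\delta_n(D,D')\to0$. If $\delta_n(D,D')<2$ for some $n$, then $D\sim D'$.
\end{Lem}
\begin{proof}
Let $D'=vDv^*$. Then $\omega_{D'}$ is the state of the vector $ve_Dv^*\in\mathcal H_D$. For $w\in\mathcal U(\mathfrak A_{\leq n})$, the vectors $we_Dw^*$ and $e_D$ give the same state on $\mathfrak A_{>n}\otimes\mathfrak A_{>n}^\op$. Hence
$$\delta_n(D,D')\leq2\|ve_Dv^*-we_Dw^*\|_{\mathcal H_D}\leq4\|v-w\|_2.$$
Since $\bigcup_n\mathcal U(\mathfrak A_{\leq n})$ is dense in $\mathcal U(Q)$, the first assertion follows.

If $\delta_n(D,D')<2$, then $\mathcal H_D$ and $\mathcal H_{D'}$ are not disjoint as representations of $\mathfrak A_{>n}\otimes\mathfrak A_{>n}^\op$. As $\mathfrak A\otimes\mathfrak A^\op$ is a matrix algebra over this algebra, there is a nonzero bounded $\mathfrak A$-bimodule map $T\colon\mathcal H_D\to\mathcal H_{D'}$. By normality it is a $Q$-bimodule map. So $Te_D$ is a nonzero $D$-central vector, and Theorem \ref{popa} gives $D\sim D'$.
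\end{proof}

\begin{Pro}\label{constant}
Let $\Lambda\curvearrowright(X,\mu)$ be a probability measure preserving action with spectral gap. Let $(D_x)_{x\in X}$ be a measurable field of Cartan subalgebras of $Q$ such that $D_{gx}\sim D_x$ for all $g\in\Lambda$ and almost all $x$. Then $D_x\sim D_{x'}$ for almost all $(x,x')\in X\times X$.
\end{Pro}
\begin{proof}
By spectral gap, there are a finite set $\Sigma\subset\Lambda$ and $\kappa>0$ such that every square integrable function $h$ from $X$ to a Hilbert space satisfies
$$\iint\|h(x)-h(x')\|^2\,d\mu(x)d\mu(x')\leq\kappa\sum_{g\in\Sigma}\int\|h(gx)-h(x)\|^2\,d\mu(x).$$
Fix $n<m$. Let $\rho_x$ be the density matrix of $\omega_{D_x}$ on $\mathfrak A_{(n,m]}\otimes\mathfrak A_{(n,m]}^\op$, and put $h(x):=\rho_x^{1/2}$, viewed as a Hilbert--Schmidt operator. The Powers--St\o rmer inequality gives
$$\|h(x)-h(x')\|^2\leq\|\rho_x-\rho_{x'}\|_1\leq2\|h(x)-h(x')\|.$$
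As $m\to\infty$, the middle term increases to $\delta_n(D_x,D_{x'})$. Therefore
$$\iint\delta_n(D_x,D_{x'})^2\,d\mu(x)d\mu(x')\leq4\kappa\sum_{g\in\Sigma}\int\delta_n(D_{gx},D_x)\,d\mu(x).$$
The right hand side tends to $0$, by Lemma \ref{tail} and dominated convergence. So $\delta_n(D_x,D_{x'})\downarrow0$ almost everywhere, and we apply Lemma \ref{tail} once more.
\end{proof}

\subsection{\bf Orbits close to an orthonormal basis}

For a nonzero projection $p\in\M_d$, we write $\tau_p$ for the state $\tau(p\,\cdot\,)/\tau(p)$. We fix $\eta:=1/100$. It is essential that the constants in the next lemma do not depend on $d$.

\begin{Lem}\label{orbit}
Let $\pi\colon G\to\mathcal U(\M_d)$ be of central type, and let $\M_d$ act unitally on a Hilbert space $\mathcal K$ with an orthonormal basis $\mathcal E$. Let $\xi\in\mathcal K$ be a unit vector such that
$$S:=\{g\in G\mid\operatorname{dist}(\pi_g\xi,\T\mathcal E)\leq\eta\}$$
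satisfies $|S|\geq(1-\eta)|G|$. Then there is an eigenprojection $p$ of $\pi$ such that $\|\omega_\xi-\tau_p\|\leq1$, where $\omega_\xi$ is the vector state of $\xi$ on $\M_d$.
\end{Lem}
\begin{proof}
For $g\in S$, choose $\zeta_g\in\T\mathcal E$ with $\|\pi_g\xi-\zeta_g\|\leq\eta$.

\begin{step}{\bf The approximate stabilizer of $\C\xi$ is a subgroup.}\end{step}

Put $\ell(h):=\min_{t\in\T}\|\pi_h\xi-t\xi\|$. Then $\ell(h^{-1})=\ell(h)$ and $\ell(hh')\leq\ell(h)+\ell(h')$. Since $|S|>|G|/2$, every $h\in G$ can be written as $g^{-1}g'$ with $g,g'\in S$. If $\zeta_g$ and $\zeta_{g'}$ are proportional, then $\ell(h)\leq2\eta$. Otherwise they are orthogonal, and $\ell(h)\geq\sqrt2-2\eta>4\eta$.

It follows that $H:=\{h\in G\mid\ell(h)\leq2\eta\}$ is a subgroup. It also follows that each line of $\mathcal K$ contains $\zeta_g$ for at most $|H|$ elements $g\in S$.

\begin{step}{\bf The vector $\xi$ is close to a joint eigenvector of $H$.}\end{step}

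Let $e$ be the projection onto $\C\xi$, and put $\bar e:=|H|^{-1}\sum_{h\in H}\pi_he\pi_h^*$. This positive operator has trace $1$ and commutes with $\pi(H)$. As $1-|\langle\pi_h\xi,\xi\rangle|^2\leq\ell(h)^2$, we have $\langle\bar e\xi,\xi\rangle\geq1-4\eta^2$. So the largest eigenvalue of $\bar e$ is at least $1-4\eta^2$, and it is simple. A corresponding unit eigenvector $\xi'$ is then a joint eigenvector of $H$, and
$$1-4\eta^2\leq\langle\bar e\xi,\xi\rangle\leq|\langle\xi,\xi'\rangle|^2+4\eta^2.$$
Let $p=p(H,\chi)$ be the eigenprojection given by $\xi'$. It has rank $d/|H|$, and $\|\xi-p\xi\|\leq3\eta$.

\begin{step}{\bf The state $\omega_\xi$ is close to $\tau_p$.}\end{step}

Let $\rho$ be the density matrix of $\omega_\xi$ with respect to $\Tr$. Define operators $U,V\colon L^2(\M_d,\tau)\to\mathcal K$ by
$$U(a):=ap\xi,\qquad V(\pi_g):=\zeta_g\quad(g\in S),\qquad V(\pi_g):=0\quad(g\notin S).$$
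Recall that $\{\pi_g\}_g$ is an orthonormal basis. By Step 1, $\|V\|\leq|H|^{1/2}$. Since $\|U(a)\|^2=d\,\|a(p\rho p)^{1/2}\|_2^2$, the operator $|U|$ is the right multiplication by $d^{1/2}(p\rho p)^{1/2}$. Hence its trace norm is $\|U\|_1=d^{3/2}\Tr((p\rho p)^{1/2})$.

For $g\in S$ we have $\|\pi_gp\xi-\zeta_g\|\leq4\eta$ by Step 2. Thus
$$(1-5\eta)d^2\leq\sum_{g\in S}\operatorname{Re}\langle\pi_gp\xi,\zeta_g\rangle\leq\|V\|\,\|U\|_1\leq|H|^{1/2}d^{3/2}\Tr\big((p\rho p)^{1/2}\big).$$
The density matrix of $\tau_p$ is $\rho':=(|H|/d)\,p$. So the last inequality says that the fidelity $F:=\Tr\big((\rho'^{1/2}\rho\,\rho'^{1/2})^{1/2}\big)$ is at least $1-5\eta$. By the Fuchs--van de Graaf inequality \cite{FG99},
$$\|\rho-\rho'\|_1\leq2\sqrt{1-F^2}\leq2\sqrt{10\eta}\leq1.\qedhere$$
\end{proof}

\subsection{\bf Conjugacy classes fixed by the compact group}

\begin{Thm}\label{fixed}
Suppose that there is a Cartan subalgebra $D\subset Q$ such that $\alpha_l(D)\sim D$ for almost every $l\in L$. Then $\pi_n$ is monomial for all but finitely many $n$.
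\end{Thm}
\begin{proof}
Put $\varepsilon:=10^{-4}$. For $n<m$, the tensor product of $\pi_{n+1},\dots,\pi_m$ is a representation of central type of $G_{(n,m]}:=G_{n+1}\times\cdots\times G_m$ in $\mathfrak A_{(n,m]}$. We denote it by $\pi$.

\begin{claim}
There is $n_0$ such that, for all $m>n_0$ and $g\in G_{(n_0,m]}$, some $w\in\mathcal N_Q(D)$ satisfies $\|\pi_g-w\|_2\leq\varepsilon$.
\end{claim}
\begin{proof}[Proof of Claim]
Cover $\mathcal U(Q)$ by countably many Borel sets of $\|\cdot\|_2$-diameter at most $\varepsilon$. For each of these sets $\mathcal V$, the set
$$W_{\mathcal V}:=\{l\in L\mid\alpha_l(D)=uDu^*\text{ for some }u\in\mathcal V\}$$
is analytic, hence measurable. One of them, say $W$, has positive measure. By Steinhaus' theorem, $W^{-1}W$ contains $\prod_{n>n_0}G_n$ for some $n_0$.

Write $g\in G_{(n_0,m]}$ as $l^{-1}l'$ with $l,l'\in W$, and take corresponding unitaries $u,u'\in\mathcal V$. Then $v:=\alpha_l^{-1}(u'u^*)$ satisfies $\|v-1\|_2\leq\varepsilon$ and $\pi_gD\pi_g^*=\alpha_g(D)=vDv^*$. So $w:=v^*\pi_g$ works.
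\end{proof}

Write $D=L^\infty(\Omega)$, with the probability measure given by $\tau$. By \cite{FM75}, there is a countable equivalence relation on $\Omega$ such that
$$L^2(Q)=\int_\Omega^\oplus\ell^2([s])\,ds,$$
where the right action of $D$ is the diagonal algebra. The trace vector is $(\delta_s)_s$. Each $w\in\mathcal N_Q(D)$ maps $\delta_s$ into $\T\mathcal E_s$ for almost every $s$, where $\mathcal E_s$ is the canonical basis of $\ell^2([s])$.

The left action of $\mathfrak A$ is decomposable. Since $D$ is maximal abelian, every decomposable operator commuting with $\mathfrak A$ is diagonal. Hence $\mathfrak A$ acts irreducibly on almost every $\ell^2([s])$. Let $\omega_s$ be the pure state of $\mathfrak A$ given by $\delta_s$.

By the Claim, for $m>n_0$ and $g\in G_{(n_0,m]}$,
$$\int_\Omega\operatorname{dist}(\pi_g\delta_s,\T\mathcal E_s)^2\,ds\leq\varepsilon^2.$$
Apply Markov's inequality twice. For each $m$, the hypothesis of Lemma \ref{orbit} then holds for $G_{(n_0,m]}$ and $\xi=\delta_s$, outside a set of $s$ of measure at most $\varepsilon^2/\eta^3=1/100$. So we can fix $s$ such that $\omega_s$ is pure and the hypothesis holds for infinitely many $m$. For these $m$ we obtain eigenprojections $p^{(m)}\in\mathfrak A_{(n_0,m]}$ with
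$$\big\|\omega_s|_{\mathfrak A_{(n_0,m]}}-\tau_{p^{(m)}}\big\|\leq1.$$

The orders of the groups $G_n$ are pairwise coprime. So every subgroup of $G_{(n_0,m]}$ is a product of subgroups of the $G_n$. By the formula for $p(H,\chi)$, it follows that $p^{(m)}=\bigotimes_{n_0<n\leq m}p_n^{(m)}$, where $p_n^{(m)}$ is an eigenprojection of $\pi_n$. Each $\pi_n$ has finitely many eigenprojections. Passing to a subsequence, we may assume that for each $n$, $p_n^{(m)}$ is eventually equal to some $p_n$. The product state $\psi:=\bigotimes_{n>n_0}\tau_{p_n}$ then satisfies
$$\big\|\omega_s|_{\mathfrak A_{>n_0}}-\psi\big\|\leq1.$$

Thus the GNS representations of these two states are not disjoint. Both are factor representations. The first is of type I, since $\omega_s$ is pure and $\mathfrak A$ is a matrix algebra over $\mathfrak A_{>n_0}$. So the factor $\mathcal R$ generated in the GNS representation of $\psi$ is of type I as well.

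The projections $p_{n_0+1}\cdots p_m$ decrease to a projection $p\in\mathcal R$ with $\psi(p)=1$. The factor $p\mathcal Rp$ is generated by commuting copies of the matrix algebras $p_n\M_{d_n}p_n$, and $\psi$ is a normal tracial state on it. Being finite and of type I, it is finite dimensional. Hence $p_n$ has rank one for all but finitely many $n$, and Lemma \ref{monomial} finishes the proof.
\end{proof}

\section{\bf Proof of Theorem \ref{thmA}}\label{proofs}

\subsection{\bf Some general lemmas}

We use the notation of Subsection \ref{construction}. The first lemma produces Cartan subalgebras.

\begin{Lem}\label{existence}
Let $\beta$ be a continuous action of $L$ on a $\rm II_1$ factor $P$, and $D\subset P$ a Cartan subalgebra. Assume that there is a Borel map $L\ni l\mapsto v_l\in\mathcal U(P)$ with $\beta_l(D)=v_lDv_l^*$. Then $(L^\infty(Y\times X)\ovt P)^L\rtimes\Gamma$ has a Cartan subalgebra.
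\end{Lem}
\begin{proof}
Identify the fixed point algebra with $L^\infty(Y\times X_0)\ovt P$, and put $A:=L^\infty(Y\times X_0)\ovt D$. This is a Cartan subalgebra of the fixed point algebra. It is with expectation in the crossed product, and it is maximal abelian there by the argument for \eqref{free}.

For $g\in\Gamma$ and $x\in X_0$, define $c(g,x)\in L$ by $gx\in X_0\,c(g,x)$. Then $\sigma_g^{-1}(A)=vAv^*$, where $v(y,x):=v_{c(g,x)^{-1}}$. So $u_gv$ normalizes $A$, and the normalizer generates the crossed product.
\end{proof}

In the next two lemmas we assume that $\Gamma$ preserves a $\sigma$-finite measure on $Y$ equivalent to $\nu$, as is the case for the core. Then $M$ has a canonical faithful normal semifinite trace $\Tr$, which is preserved by the expectation $E_B$.

\begin{Lem}\label{locate}
Let $q\in L^\infty(Y)$ be a nonzero projection of finite trace, and $A$ a Cartan subalgebra of $P:=qMq$. Then $A\preceq_PBq$.
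\end{Lem}
\begin{proof}
We normalize the trace on $P$. The dual coaction $bu_g\mapsto bu_g\otimes u_g$ restricts to a trace preserving embedding
$$\Delta\colon P\to\widetilde P:=P\ovt L\Gamma.$$
Fix $j$ and write $\widetilde P=P_j\ovt L\Gamma_j$, where $P_j:=P\ovt L(\prod_{i\neq j}\Gamma_i)$. Let $z\in\Delta(P)'\cap\widetilde P$ be a nonzero projection. The normalizer of $\Delta(A)z$ generates an algebra containing $\Delta(P)z$.

Suppose that $\Delta(A)z\not\preceq_{\widetilde P}P_j$. Then Theorem \ref{dichotomy} gives a $\Delta(P)z$-central state $\Phi$ on $z(P_j\ovt\B(\ell^2\Gamma_j))z$. For $g\in\Lambda_j$, the unitary $u_g$ commutes with $q$, so that $qu_g\otimes u_g$ is a unitary in $\Delta(P)$. Hence $f\mapsto\Phi(z(1\otimes f)z)$ is a $\Lambda_j$-invariant mean on $\ell^\infty(\Gamma_j)$. This is impossible, as $\Lambda_j$ is not amenable.

Thus Proposition \ref{uniform} applies to $\Delta(A)\subset P_j\ovt L\Gamma_j$. Take the finite set $K_j\subset\Gamma_j$ which it provides for $\varepsilon=1/(2k)$, and put $K:=K_1\times\cdots\times K_k$. For $a\in\mathcal U(A)$, the distance from $\Delta(a)$ to $L^2(P)\otimes\ell^2(K)$ is at most $1/2$. Therefore
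$$\sum_{g\in K}\|E_B(au_g^*)\|_2^2\geq\frac34\qquad(a\in\mathcal U(A)).$$
Since $q$ is central in $B$, we have $E_B(au_g^*)=E_{Bq}(a\,qu_g^*q)$. The conclusion follows from Theorem \ref{popa}(1).
\end{proof}

\begin{Lem}\label{conjugate}
If $M$ has a Cartan subalgebra, then there are a nonzero projection $z\in\mathcal Z(B)$ of finite trace and a Cartan subalgebra $A\subset zMz$ with $\mathcal Z(B)z\subset A\subset Bz$.
\end{Lem}
\begin{proof}
Fix $q$ as in Lemma \ref{locate}. By Subsection \ref{cores} and Lemma \ref{kadison}, $P:=qMq$ has a Cartan subalgebra $A_0$. Put $Z:=\mathcal Z(B)q$. We have $A_0\preceq_PBq$ by Lemma \ref{locate}. Taking relative commutants gives $Z\preceq_PA_0$.

So there are projections $z_1\in Z$ and $e\in A_0$, a unital normal $*$-homomorphism $\theta\colon Zz_1\to A_0e$, and a nonzero partial isometry $v\in z_1Pe$ with $bv=v\theta(b)$ for $b\in Zz_1$. The algebra $C:=\theta(Zz_1)'\cap ePe$ contains $v^*v$, and $A_0e$ is maximal abelian in $C$. By Lemma \ref{kadison}, after multiplying $v$ on the right by a partial isometry in $C$, we may assume that $v^*v\in A_0$.

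Put $f:=vv^*$ and $A_1:=vA_0v^*$. Then $A_1$ is a Cartan subalgebra of $fMf$. It commutes with $Z$, so that $A_1\subset fBf$ by \eqref{free}.

The algebra $B$ is of type $\rm II_1$. By Lemma \ref{kadison}, $A_1$ contains a projection $f_0$ whose center valued trace in $B$ is $z/m$, for some integer $m$ and some nonzero projection $z\in Z$. Choose partial isometries $w_1,\dots,w_m\in Bz$ with $w_i^*w_i=f_0$ and $\sum_iw_iw_i^*=z$. Then $A:=\sum_iw_iA_1w_i^*$ is a Cartan subalgebra of $zMz\cong f_0Mf_0\otimes\M_m$. It lies in $Bz$, and it contains $\mathcal Z(B)z$ by maximality.
\end{proof}

\subsection{\bf Proof of Theorem \ref{thmA}}

\begin{proof}[Proof of Theorem \ref{thmA}]
The implication $\rm(i)\Rightarrow(ii)$ was recalled in Subsection \ref{cores}.

Assume (iii), and let $\pi_n$ be monomial for $n>n_0$. Choose maximal abelian subalgebras $D_n\subset\M_{d_n}$, invariant under $\Ad\pi_n(G_n)$ for $n>n_0$. Then $D:=\overline\bigotimes_nD_n$ is a Cartan subalgebra of $Q$. Lemma \ref{existence} applies with $v_l:=\bigotimes_{n\leq n_0}\pi_n(l_n)$, and gives (i).

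Assume (ii). After replacing $Y$ with its Maharam extension, we may assume that $\Gamma$ preserves a $\sigma$-finite measure on $Y$ and that $M$ itself has a Cartan subalgebra. Take $z$ and $A$ as in Lemma \ref{conjugate}. Write $z=1_S$, where $S\subset Y\times X$ is an $L$-invariant Borel set.

The algebra $A$ is Cartan in $Bz$ and contains its center. Disintegrate $A$ over $S\cap(Y\times X_0)$, and extend the resulting field equivariantly. We obtain a measurable field $(D_w)_{w\in S}$ of Cartan subalgebras of $Q$ such that
$$A=\{b\in Bz\mid b(w)\in D_w\text{ a.e.}\},\qquad D_{wl}=\alpha_l^{-1}(D_w).$$

\begin{claim}
For $g\in\Gamma$, we have $D_{g^{-1}w}\sim D_w$ for almost every $w\in S\cap gS$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $u\in\mathcal N_{zMz}(A)$ and put $c:=E_B(uu_g^*)$. For $a\in A$ we have $c\,\sigma_g(a)=(uau^*)\,c$. Use this for a countable dense set of elements $a$. For almost every $w\in S\cap gS$, we find that the closure of $D_wc(w)$ in $L^2(Q)$ is invariant under right multiplication by $D_{g^{-1}w}$. If $c(w)\neq0$, then its adjoint is a bimodule as in Theorem \ref{popa}(2), and so $D_{g^{-1}w}\sim D_w$.

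Now $zu_gz$ lies in the $\|\cdot\|_2$-closed span of countably many normalizing unitaries, and $E_B(zu_gzu_g^*)=1_{S\cap gS}$. Hence the supports of the corresponding elements $c$ cover $S\cap gS$ up to a null set.
\end{proof}

Recall that $\Lambda$ acts trivially on $Y$. So we can fix $y\in Y$ such that the section $S_y\subset X$ has positive measure and the Claim holds on $\{y\}\times S_y$, almost everywhere, for all $g\in\Lambda$.

Enumerate $\Lambda$. By ergodicity, for almost every $x\in X$ there is a first element $g(x)\in\Lambda$ with $g(x)x\in S_y$. The function $x\mapsto g(x)$ is $L$-invariant. Put $D_x':=D_{(y,g(x)x)}$. Then
$$D'_{gx}\sim D'_x\quad(g\in\Lambda),\qquad D'_{xl}=\alpha_l^{-1}(D'_x)\quad(l\in L).$$
By Proposition \ref{constant}, almost all $D'_x$ lie in a single conjugacy class. By Fubini's theorem, there is $x$ such that $\alpha_l^{-1}(D'_x)=D'_{xl}\sim D'_x$ for almost every $l\in L$. Theorem \ref{fixed} now gives (iii).
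\end{proof}

\subsection{\bf Proof of Corollary \ref{corB}}\label{examples}

We first construct the finite groups. We write $\pi^{\boxtimes k}$ for the outer tensor power of $\pi$. It is a representation of central type of $G^k$ whenever $\pi$ is of central type.

\begin{Pro}\label{groups}
Let $p_1,p_2,r$ be distinct odd primes with $p_1\equiv p_2\equiv-1\pmod r$. There is a representation $\pi$ of central type, of degree $d=p_1p_2r$, such that $\pi^{\boxtimes k}$ is monomial if and only if $k$ is even.
\end{Pro}
\begin{proof}
\textit{Construction.} Let $V$ be a plane over a field of odd prime order $p$, with a symplectic form $[\cdot,\cdot]$. Then $\M_p$ has a basis of Weyl unitaries $(W_v)_{v\in V}$ with
$$W_vW_w=e^{2\pi i[v,w]/p}\,W_{v+w}.$$
A linear map $s$ of $V$ which preserves the form induces an automorphism $W_v\mapsto W_{sv}$. One which reverses the form induces a $*$-anti-automorphism by the same formula.

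For $i=1,2$, let $V_i$ be the field with $p_i^2$ elements, regarded as a plane over its prime field, with any symplectic form. Multiplication by $b\in V_i$ has determinant $b^{p_i+1}$, and the Frobenius map has determinant $-1$. Fix $a_i\in V_i^\times$ of order $r$. Then $a_i^{p_i+1}=1$, and $a_i$ is not in the prime field. Put $V_3:=(\Z/r\Z)^2$ and
$$G:=(V_1\times V_2)\rtimes V_3,$$
where $c=(c_1,c_2)\in V_3$ acts on $V_i$ by multiplication by $a_i^{c_i}$.

Define an action $\gamma$ of $G$ on $\M_d=\M_{p_1}\otimes\M_{p_2}\otimes\M_r$ as follows. The element $(v_1,v_2)$ acts by $\Ad(W_{v_1}\otimes W_{v_2}\otimes1)$. The element $c$ acts on $\M_{p_i}$ by the automorphism induced by $a_i^{c_i}$, and on $\M_r$ by $\Ad W_c$. The fixed point algebra of $V_1\times V_2$ is $\M_r$, so that of $G$ is $\C$. Since $|G|=d^2$, we have $\gamma=\Ad\pi$ for a representation $\pi$ of central type.

\medskip
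\textit{Even powers.} Let $t$ be the $*$-anti-automorphism of $\M_d$ induced by the following three maps:
\begin{itemize}
\item the Frobenius map on $V_1$;
\item multiplication on $V_2$ by an element $b$ with $b^{p_2+1}=-1$;
\item the map $(c_1,c_2)\mapsto(c_1,-c_2)$ on $V_3$.
\end{itemize}
We have $t\circ\Ad u\circ t^{-1}=\Ad t(u)^*$ for unitaries $u$, and $a_1^{p_1}=a_1^{-1}$. So $t$ normalizes $\gamma(V_1\times V_2)$, and $t\gamma_{(c_1,c_2)}t^{-1}=\gamma_{(-c_1,c_2)}$. Thus $t$ normalizes $\gamma(G)$, that is, $t(\pi_h)\in\T\pi(G)$ for all $h\in G$.

Identify $\M_d\otimes\M_d$ with $\B(L^2(\M_d))$ by $(x\otimes x')\xi:=x\,\xi\,t(x')$. Then $\pi_g\otimes\pi_h$ permutes the orthonormal basis $\{\pi_{g'}\}_{g'\in G}$ up to scalars. Hence $\pi^{\boxtimes2}$ is monomial, and so is every even power.

\medskip
\textit{Odd powers.} Let $k$ be odd, and suppose that $\pi^{\boxtimes k}$ is monomial. By Lemma \ref{monomial}, some subgroup $H<G^k$ of order $d^k$ has a joint eigenvector. In particular, commuting elements of $H$ have commuting images.

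For $i=1,2$, the group $V_i^k$ is a normal Sylow subgroup of $G^k$. So $U_i:=H\cap V_i^k$ is a subspace of dimension $k$. The Weyl relations show that $U_i$ is isotropic for the direct sum of the symplectic forms. It is invariant under the image $C$ of $H$ in $V_3^k$, and $C$ has dimension $k$ over $\Z/r\Z$.

Fix $i$. For $1\leq j\leq k$, let $\lambda_{i,j}\colon C\to\Z/r\Z$ be the $i$-th coordinate in the $j$-th copy of $V_3$. Then $C$ acts on the $j$-th copy of $V_i$ through $a_i^{\lambda_{i,j}}$. If $\lambda_{i,j}\neq0$, this module is simple of dimension two, with eigencharacters $a_i^{\pm\lambda_{i,j}}$. So the isotypic components of $V_i^k$ are obtained by grouping the indices $j$ according to $\pm\lambda_{i,j}$. These components are non-degenerate and mutually orthogonal.

The submodule $U_i$ is the direct sum of its intersections with the components. Each intersection is isotropic, and $\dim U_i=k$. Hence a component with $m$ indices meets $U_i$ in dimension exactly $m$. If the corresponding functional is nonzero, this intersection is a sum of two-dimensional simple modules, and so $m$ is even.

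Therefore, up to sign, there are at most $(k-1)/2$ distinct nonzero functionals among $\lambda_{i,1},\dots,\lambda_{i,k}$. This holds for both $i=1$ and $i=2$. Since the $\lambda_{i,j}$ separate the points of $C$, we get $\dim C\leq k-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
By Dirichlet's theorem, there are infinitely many mutually disjoint triples of primes as in Proposition \ref{groups}. Let $\pi_n$ be the corresponding representations. Their degrees are pairwise coprime. Define $L$, $Q$ and $\alpha$ from them.

Let $\Gamma=\Lambda*\Z$, where $\Lambda$ is free of rank two. Let $X:=L^\Gamma$, with the Bernoulli action of $\Gamma$ and the diagonal right action of $L$. The representation of $\Gamma$ on $L^2(X)\ominus\C$ is a multiple of the regular representation, so $\Lambda\curvearrowright X$ has spectral gap. If $g\neq e$ and $gx\in xL$, then $x_{g^{-2}}=x_{g^{-1}}x_e^{-1}x_{g^{-1}}$, which happens only on a null set. So $\Gamma\curvearrowright X/L$ is essentially free.

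Let $T$ be an ergodic nonsingular transformation of $Y$. Let $\Lambda$ act trivially on $Y$, and let the generator of $\Z$ act by $T$. Put
$$N_T:=(L^\infty(Y\times X)\ovt Q)^L\rtimes\Gamma.$$
By \eqref{center}, $N_T$ is a factor, and its flow of weights is the associated flow of $T$. By \cite{Kr76}, the flow of weights of every type III factor arises in this way.

The factor $N_T^{\ovt k}$ is the algebra of Theorem \ref{thmA} for the data $\pi_n^{\boxtimes k}$, $\Gamma^k$, $\Lambda^k$, $X^k$ and $Y^k$. All the hypotheses pass to these products. So (1) follows from Theorem \ref{thmA} and Proposition \ref{groups}.

Since each $\pi_n^{\boxtimes2}$ is monomial, $Q\ovt Q$ has a Cartan subalgebra which is invariant under $L\times L$. In particular it is invariant under $L\times\{e\}$. Lemma \ref{existence}, applied to the action $\alpha\otimes\mathrm{id}$, gives a Cartan subalgebra in $N_T\ovt Q\cong N_T\ovt R$. This proves (2).

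Finally, let $Y$ be a point, so that $N:=N_T=B\rtimes\Gamma$ is a $\rm II_1$ factor. Consider the conjugation representation of $\Gamma$ on $L^2(N)\ominus\C$. Since $Q^L=\C$, its part on $L^2(B)\ominus\C$ is contained in $(L^2(X)\ominus\C)\otimes L^2(Q)$, which is a multiple of the regular representation. Its part on $L^2(N)\ominus L^2(B)$ is weakly contained in the regular representation, because nontrivial elements of $\Gamma$ have cyclic centralizers. So there are no almost invariant vectors, and $N$ is full.
\end{proof}

\end{document}
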